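# The Kähler–Ricci flow past its singularities is smooth on the ample locus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Boucksom–Tsuji conjecture: on a compact Kähler manifold with pseudoeffective canonical bundle, the Kähler–Ricci flow continues for all time, and on each bounded time interval it is smooth on a Zariski open set. More generally, on any compact complex manifold, the arbitrarily twisted Chern–Ricci flow continues canonically while its reference form is big, and it is smooth on the whole ample locus. The main tool is a finite-difference version of the largest-eigenvalue estimate of Chu, Tosatti and Weinkove. It also gives the optimal $C^{1,1}$ regularity of envelopes in all big classes.

## 1. Introduction

### The problem and previous results

If $K_X$ is not nef, the Kähler–Ricci flow on a compact Kähler manifold $X$ becomes singular in finite time. Feldman, Ilmanen and Knopf asked how to continue it [FIK, §10, Question 8]. Boucksom and Tsuji proposed the following answer ([BTs, Conjecture 1]; see also [Tô]). We normalize $c_1(K_X)=\{-\mathrm{Ric}\,\omega\}$.

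**Conjecture.** *Let $(X,\omega)$ be compact Kähler with $K_X$ pseudoeffective. There are closed positive currents $\omega(t)\in e^{-t}\{\omega\}+(1-e^{-t})c_1(K_X)$, with $\omega(0)=\omega$, having the following property. For each $S>0$ there is a nonempty Zariski open set on which, for $0\le t<S$, the $\omega(t)$ are Kähler forms solving $\partial_t\omega(t)=-\mathrm{Ric}\,\omega(t)-\omega(t)$.*

After the first singular time the classes are big but not nef. They are therefore not limits of Kähler classes, and the usual approximation by smooth flows is unavailable. The best previous results that I know are these.

* Song and Tian [ST] constructed the flow through singularities for projective varieties with rational initial class, using the minimal model program.
* Tô [Tô] constructed a viscosity flow on manifolds of general type. Dang [Da] constructed pluripotential flows in big classes on Kähler manifolds, including the case where $K_X$ is pseudoeffective. In the space variables, these results give continuity of the potential on a Zariski open set.
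* Guyett and Mc Gowan [GM] recently proved that solutions of the *elliptic* Monge–Ampère equation in a big class are smooth on the ample locus, for manifolds in Fujiki's class.

Recent work of Hacon and Xie on the Kähler minimal model program (see [LPWZ]) may allow the approach of [ST] to be extended to the untwisted Kähler case. I am not aware that this has been done. Our proof uses no birational geometry and also covers arbitrary twists and non-Kähler manifolds.

### Results

Let $X$ be a compact connected complex manifold of dimension $n$ with a Hermitian metric $\omega$. Write $dd^c=i\partial\bar\partial$. A *form* means a smooth real $(1,1)$-form, not necessarily closed.

A *strict potential* for a form $\theta$ is a quasi-psh function $\psi\le0$ such that $\theta+dd^c\psi\ge\delta\omega$ for some $\delta>0$, the set $\{\psi=-\infty\}$ is analytic, and $\psi$ is smooth off this set. The form is *big* if it has a strict potential. Its *ample locus* $\mathrm{Amp}(\theta)$ is the union of the sets $\{\psi>-\infty\}$. By Demailly's regularization [De], these are the usual notions. Taking regularized maxima and using the Noetherian property, one finds a strict potential that is finite exactly on $\mathrm{Amp}(\theta)$. Put
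$$P_\theta(h)=\sup\{u:\ u\text{ is }\theta\text{-psh},\ u\le h\},\qquad V_\theta=P_\theta(0).$$

**Theorem A.** *Let $\chi$ be any form, and put*
$$\theta_t=\omega+t\chi,\qquad T=\sup\{t:\theta_t\text{ is big}\},\qquad \mathcal U=\{(x,t):0\le t<T,\ x\in \mathrm{Amp}(\theta_t)\}.$$
*The set $\mathcal U$ is open in $X\times[0,T)$. There is a unique $\varphi\in C^\infty(\mathcal U)$ such that*
$$\omega_t:=\theta_t+dd^c\varphi_t>0,\qquad \dot\varphi=\log(\omega_t^n/\omega^n),\qquad\varphi_0=0,$$
*and $\varphi_t-V_{\theta_t}$ is bounded on $\mathcal U\cap\{t\le S\}$ for every $S<T$. Moreover:*

1. *$\ddot\varphi\le n/t$.*
2. *If $\chi$ is big, then $\omega_t/t\to\chi+dd^cv$ in $C^\infty_{\rm loc}(\mathrm{Amp}(\chi))$ as $t\to\infty$. Here $v$ is the largest smooth function on $\mathrm{Amp}(\chi)$ that is bounded above and satisfies $\chi+dd^cv>0$ and $(\chi+dd^cv)^n=e^v\omega^n$.*

For $\chi=-\mathrm{Ric}\,\omega$ we have $\partial_t\omega_t=-\mathrm{Ric}\,\omega_t$. This is the Kähler–Ricci flow if $\omega$ is Kähler, and the Chern–Ricci flow in general. Smoothness holds jointly in space and time, across the singular times. Assertion 1 says that the scalar curvature $\mathrm{tr}_{\omega_t}\mathrm{Ric}\,\omega_t$ is at least $-n/t$ throughout.

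**Corollary.** *The Boucksom–Tsuji conjecture holds.*

*Proof.* Take $\chi=-\mathrm{Ric}\,\omega$. Since $K_X$ is pseudoeffective, $T=\infty$. Each $\varphi_t$ is bounded above, so it extends to a $\theta_t$-psh function on $X$. Put $\omega(t)=e^{-t}\omega_{e^t-1}$. The sets $\mathrm{Amp}(\theta_t)$ decrease with $t$ (see §6), so $\mathrm{Amp}(\theta_{e^S-1})$ is the required open set. ∎

Theorem A follows from a smoothing theorem for rough initial data.

**Theorem B.** *Let $(\theta_t)_{0\le t\le S}$ be a smooth family of forms, $\mu$ a smooth positive volume form, and $\varphi_0$ a $\theta_0$-psh function. Let $\Omega=\{\rho>-\infty\}$, where $\rho$ is a strict potential for some form. Suppose that $\beta\in C^\infty(\Omega\times[0,S])$ satisfies*
$$\theta_t+dd^c\beta_t\ge3\delta\omega,\qquad\dot\beta\le C_*,\qquad\beta_0\le\varphi_0+C_*$$
*for constants $\delta,C_*>0$. Then the largest viscosity subsolution $\varphi$ of*
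$$(\theta_t+dd^c\varphi_t)^n=e^{\dot\varphi_t}\mu \tag{1.1}$$
*with initial values at most $\varphi_0$ is a smooth solution on $\Omega\times(0,S)$, with $\theta_t+dd^c\varphi_t>0$. As $t\to0$, $\varphi_t\to\varphi_0$ pointwise on $\Omega$ and in $L^1(X)$.*

*On compact subsets, all derivatives of $\varphi$ are bounded in terms of $X,\omega,\mu,S,\rho,\beta,\delta,C_*$ and upper bounds for $\sup\varphi_0$ and for the $C^k$ norms of the family $\theta_t$.*

For example, suppose as in [Da] that $\theta_t\ge a(t)\theta$, with $\theta$ big and $a$ smooth, positive and increasing, and that $\varphi_0-V_{\theta_0}$ is bounded. Then one can take $\beta=a(t)\psi$, with $\psi$ a strict potential for $\theta$. Theorem B also recovers the theorem of [GM] for smooth densities on Kähler manifolds (Remark 5.3).

**Theorem C.** *Let $\theta$ be a big form and $h$ a semiconcave function on $X$, for example a minimum of finitely many $C^{1,1}$ functions. Then $P_\theta(h)\in C^{1,1}_{\rm loc}(\mathrm{Amp}(\theta))$.*

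This regularity was known for big line bundles [Be], for Kähler classes [To], for Hermitian metrics [CZ], and for nef and big classes [CTW2]. For general big classes on Kähler manifolds, the known result was a bound on the Laplacian [BD, DT].

### The method

Chu, Tosatti and Weinkove [CTW1] apply the maximum principle to a quantity built from $\log\lambda_1(\nabla^2u)-Au$, where $\lambda_1$ is the largest eigenvalue of the real Hessian. Their key idea is to let the maximizing vector $V$ vary. The gain from turning $V$ towards $JV$ is just enough to pay for the logarithm.

We have no smooth solutions to differentiate, so we integrate this idea. In a chart, we maximize a second difference over holomorphic discs $f$:
$$M_ru(x)=\max_f\tfrac12\big[u(x+f(r))+u(x+f(-r))\big].$$
Turning $V$ towards $JV$ now corresponds to letting $r$ be complex and depend holomorphically on $x$. The logarithm becomes a Legendre transform,
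$$\mathcal K_cu=\inf_r\big[M_ru+Kr^2+c\log(c/r^2)\big].$$
Indeed, for smooth $u$ one has $\mathcal K_cu=u+c+c\log(K+\Lambda)+o(c)$, where $\frac12\lambda_1^+\le\Lambda\le\frac12\lambda_1^++|Du|$. This expansion is only motivation.

We prove that $\mathcal K_c$ preserves $\theta$-psh functions up to an error $O(c)$. With circle means in place of two-point means, it also preserves subsolutions of (1.1) up to $O(c)$. Maximizing over all discs makes $\mathcal K_c$ independent of the chart up to the same error, so the local transforms can be glued.

Several other ideas are borrowed. Obtaining regularity of a Perron envelope by transforming it goes back to Bedford and Taylor [BT]. The Legendre transform is Kiselman's [Ki], and its use together with a strict potential follows [BD, DT]. The time rescaling is as in [GLZ, Da]. The test function in Step 4 of §5 is of the type used in [ST].

## 2. Subsolutions

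Fix $(\theta_t)_{0\le t\le S}$ and $\mu$. Put $F(\alpha)=\log(\alpha^n/\mu)$ if $\alpha>0$, and $F(\alpha)=-\infty$ otherwise. This function is concave and nondecreasing. In a chart we identify forms with Hermitian matrices and write $F(A)=\log\det A-\gamma(x)$. By convention, $\log\det A=-\infty$ unless $A>0$.

Let $\kappa\in\mathbb R$. An upper semicontinuous (usc) function $u$, with values in $[-\infty,\infty)$, is a *$\kappa$-subsolution* if
$$\dot q\le F(\theta_t+\kappa\omega+dd^cq)+\kappa \tag{2.1}$$
at every point with $t>0$ where a smooth function $q$ touches $u$ from above. A *subsolution* is a $0$-subsolution. The class of $\kappa$-subsolutions is stable under finite maxima, usc regularized suprema of families locally bounded above, decreasing limits and locally uniform limits [CIL].

We will use the following **mollification principle**. If a semiconvex function satisfies an inequality of the form (2.1) almost everywhere in a chart, then its mollifications satisfy it everywhere, with mollified coefficients. This follows from Jensen's inequality, because the singular part of the distributional Hessian is nonnegative.

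**Lemma 2.1.** *Locally in $X\times(0,S)$, every $\kappa$-subsolution is a decreasing limit of bounded ones, and every bounded one is a decreasing limit of smooth ones.*

*Proof.* For the first claim use $\max(u,N|x|^2-j)$, with $N$ large.

If $u$ is bounded, its sup-convolutions $u^j$ in $(x,t)$ are semiconvex and decrease to $u$. On a smaller set they satisfy (2.1) almost everywhere, with errors in $\theta_t+\kappa\omega$ and $\gamma$ that tend to zero uniformly. Choose fine mollifications $\tilde u^j$ with $|\tilde u^j-u^j|\le2^{-j-2}$. For suitable $\varepsilon_j\downarrow0$, the functions
$$\tilde u^j+2^{-j}+\varepsilon_j(|x|^2+S-t)$$
are smooth $\kappa$-subsolutions decreasing to $u$. ∎

Two consequences follow by passing to the limit. For $t>0$, the slice $u_t$ of a subsolution is $\theta_t$-psh or identically $-\infty$. A convex combination of $\kappa_i$-subsolutions is a $\kappa$-subsolution, where $\kappa$ is the same combination of the $\kappa_i$.

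Suppose $w$ is smooth on $X\times[0,S')$ and $\dot w\ge F(\theta_t+dd^cw)$. Then every subsolution with $u_0\le w_0$ satisfies $u\le w$ there. Indeed, for $S''<S'$, a positive maximum of $u-w-\varepsilon/(S''-t)$ would contradict (2.1).

Let $h$ be usc on $X$. For every smooth $h'\ge h$, this comparison bounds all subsolutions with $u_0\le h$ by $h'+C_{h'}t$. Their usc regularized supremum therefore has initial values at most $h$. It is the **largest subsolution** with this property, and we denote it by $\Pi(h)$. It has the following properties.

* $\Pi(h)\le\sup h+Ct$.
* If $h_j\downarrow h$, then $\Pi(h_j)\downarrow\Pi(h)$, because the limit is a competitor.
* $\Pi(h)$ dominates every subsolution $u$ with $u_0\le h$ on a shorter interval $[0,S')$. To see this, extend $u-\varepsilon/(S''-t)$ by $-\infty$ for $t\ge S''$, where $S''<S'$. In particular, $\Pi(h)$ is compatible with changing $S$.

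## 3. The transform

Choose finitely many charts, each defined near the closed ball $\overline B_4\subset\mathbb C^n$, whose unit balls $B_1^i$ cover $X$. Let $G$ be $\{\pm1\}$ or the unit circle, with Haar probability measure $d\nu$. In both cases $\int_G\zeta\,d\nu=0$.

Let $\mathcal D$ be the set of holomorphic maps $f$ from the unit disc to $\overline B_1$ with $f(0)=0$. It is compact. Its members satisfy $|f(w)|\le|w|$, and their derivatives are uniformly bounded on $|w|\le\frac12$.

For $u$ usc, $x\in B_2^i$, $0<r\le\frac12$ and $0<c\le\frac14$, define
$$M^i_ru(x)=\max_{f\in\mathcal D}\int_Gu(x+f(r\zeta))\,d\nu(\zeta),$$
$$\mathcal K^i_cu(x)=\inf_{0<r\le\sqrt c}\Big[M^i_ru(x)+Kr^2+c\log\frac c{r^2}\Big].$$
The constant $K\ge2$ is fixed in Lemma 3.1. If $u$ depends on $t$, we apply these operations at each time.

Both functions are usc, jointly in $(x,t)$. We have $M_r^iu\ge u$, and $M_r^iu$ is nondecreasing in $r$, since $\mathcal D$ is stable under $f\mapsto f(a\,\cdot)$ for $|a|\le1$. Compactness of $\mathcal D$ shows that $M_r^i$ commutes with decreasing limits. Hence so does $\mathcal K_c^i$.

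**Lemma 3.1.** *There are constants $K$ and $C$, depending only on the charts, $\omega$, $\mu$ and $C^2$ bounds for the forms, such that:*

* *(a) if $G$ is the circle and $u$ is a subsolution, then $\mathcal K_c^iu$ is a $Cc$-subsolution;*
* *(b) if $G=\{\pm1\}$ and $u$ is $\theta$-psh, then $\mathcal K_c^iu$ is $(\theta+Cc\,\omega)$-psh.*

*Proof.* We prove (a) first. By Lemma 2.1, whose proof applies near $\overline B_3$, we may assume that $u$ is smooth there, on a given compact time interval in $(0,S)$.

For $\sigma\in\mathbb C$ with $s=\mathrm{Re}\,\sigma<\frac12\log c$, put
$$U_f(x,t,\sigma)=\int_Gu(x+f(e^\sigma\zeta),t)\,d\nu+Ke^{2s},\qquad \Psi=\max_fU_f=M^i_{e^s}u+Ke^{2s}.$$
The last equality holds because $\mathcal D$ is invariant under rotations of the disc. For a complex linear form $\ell$ on $\mathbb C^n$, let $H_\ell U$ be the Hermitian form on $\mathbb C^n$ obtained by evaluating the Levi form of $U$ in $(x,\sigma)$ on the vectors $(\xi,\ell(\xi))$.

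*Step 1: one disc.* We claim that for a uniform $C_0$, all $K\ge C_0$ and all $\ell$,
$$\dot U_f+\gamma\le\log\det(\theta_t+C_0cI+H_\ell U_f)+C_0c. \tag{3.1}$$

Fix $(x_0,t,\sigma_0)$ and set
$$w(x)=e^{\sigma_0+\ell(x-x_0)},\qquad y_\zeta(x)=x+f(\zeta w(x)).$$
The maps $y_\zeta$ are holomorphic near $x_0$. At $x_0$ we therefore have
$$H_\ell U_f=\int_Gy_\zeta^*(dd^cu)\,d\nu+K\,i\,dw\wedge d\bar w .$$

Write $y_\zeta=x+p_\zeta$ and $dy_\zeta(\xi)=\xi+e_\zeta$, where $e_\zeta=\zeta f'(\zeta w)\,dw(\xi)$. Then $|p_\zeta|\le|w|$ and $|e_\zeta|\le C|dw(\xi)|$. Since $\int\zeta\,d\nu=0$,
$$\int p_\zeta\,d\nu=O(|w|^2),\qquad\int e_\zeta\,d\nu=O(|w|\,|dw(\xi)|).$$
Taylor expansion and $|w|^2\le c$ now give
$$\int y_\zeta^*\theta_t\,d\nu\le\theta_t+C_0cI+C_0\,i\,dw\wedge d\bar w,\qquad\int\gamma(y_\zeta)\,d\nu\ge\gamma-C_0c .$$
Fix $K=\max(C_0,2)$. Then
$$\theta_t+C_0cI+H_\ell U_f\ \ge\ \int y_\zeta^*(\theta_t+dd^cu)\,d\nu. \tag{3.2}$$

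By concavity of $\log\det$ and the inequality satisfied by $u$, the $\log\det$ of the right side is at least
$$\dot U_f+\gamma-C_0c+\int\log|\det dy_\zeta|^2\,d\nu.$$
The Jacobian $\det dy_\zeta=1+\zeta\,dw(f'(\zeta w))$ is holomorphic in $\zeta$ near the closed unit disc and equals $1$ at $\zeta=0$. The last integral is thus nonnegative by the submean inequality. This proves (3.1).

*Step 2: the maximum over discs.* The $U_f$ are locally uniformly bounded in $C^2$, so $\Psi$ is semiconvex. At each point where $\Psi$ is twice differentiable, some $U_f$ touches it from below. There $\dot\Psi=\dot U_f$ and $D^2\Psi\ge D^2U_f$. So $\Psi$ satisfies (3.1) almost everywhere, for all $\ell$.

By the mollification principle, fine mollifications $\Psi^\varepsilon$ in $(x,t,\sigma)$ satisfy (3.1) for all $\ell$, with $C_0+1$ in place of $C_0$. They are independent of $\mathrm{Im}\,\sigma$. Letting $|\ell|\to\infty$ shows that $\Psi^\varepsilon_{ss}\ge0$. After adding $\varepsilon s^2$, which preserves (3.1), we may assume $\Psi^\varepsilon_{ss}>0$.

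*Step 3: the infimum over radii.* The function $\Psi-2cs$ tends to $+\infty$ as $s\to-\infty$. It is strictly increasing where $e^{2s}>c/K$. Locally in $(x,t)$, there is therefore a compact interval $J\subset(-\infty,\frac12\log c)$ that contains its minimizers and at whose endpoints it exceeds its minimum by a fixed positive amount.

For small $\varepsilon$, the function $\Psi^\varepsilon-2cs$ then has a unique minimizer in $J$. This minimizer is interior and depends smoothly on $(x,t)$. The minimum value $\Phi^\varepsilon$ satisfies
$$\dot\Phi^\varepsilon=\dot\Psi^\varepsilon,\qquad
\Phi^\varepsilon_{j\bar k}=\Psi^\varepsilon_{j\bar k}-\frac{\Psi^\varepsilon_{js}\Psi^\varepsilon_{\bar ks}}{\Psi^\varepsilon_{ss}}=(H_\ell\Psi^\varepsilon)_{j\bar k}\quad\text{for }\ \ell_j=-\frac{2\Psi^\varepsilon_{js}}{\Psi^\varepsilon_{ss}}.$$
Hence $\Phi^\varepsilon$ is a $Cc$-subsolution. Since $\Phi^\varepsilon+c\log c\to\mathcal K_c^iu$ locally uniformly, (a) follows.

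For (b), convolution and a small quadratic correction show that $u$ is a decreasing limit of smooth $\theta$-psh functions near $\overline B_3$. The proof of (3.2) used only $\int\zeta\,d\nu=0$, so it gives $\theta+C_0cI+H_\ell U_f\ge0$. Steps 2 and 3 apply unchanged to this inequality. ∎

**Gluing.** Choose $L\ge1$ so that, for every $x\in B_2^i\cap B_2^j$, the transition map $\Gamma$ from chart $i$ to chart $j$ is defined and $L$-Lipschitz on the ball of radius $1/L$ about $x$. If $f\in\mathcal D$, then
$$w\mapsto\Gamma(x+f(w/L))-\Gamma(x)$$
also belongs to $\mathcal D$. Thus $M^i_{r/L}u\le M_r^ju$, and
$$\mathcal K_c^iu\le\mathcal K_c^ju+2c\log L\quad\text{on }B_2^i\cap B_2^j. \tag{3.3}$$

Choose smooth functions $\eta_i\le0$ on $B_2^i$, equal to $0$ on $B_1^i$ and to $-2\log L$ outside $B^i_{3/2}$. Define
$$\mathcal K_cu(x)=\max_{i:\,x\in B_2^i}\big(\mathcal K_c^iu(x)+c\,\eta_i(x)\big).$$

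**Proposition 3.2.**

1. *Both assertions of Lemma 3.1 hold for $\mathcal K_c$ on all of $X$, with a constant $C_1$ having the same dependence.*
2. *If $u\le h$ and $h$ is semiconcave, then $\mathcal K_cu\le h+C_hc$, with $C_h\ge1$ independent of $u$ and $c$.*
3. *Suppose $x\in B_1^i$, $u(x)$ is finite, $E\ge1$, and $\mathcal K_cu(x)\le u(x)+cE$ for all $c\in(0,\frac14]$. Then*
$$M_r^iu(x)-u(x)\le e^{2E}r^2\qquad\text{whenever }r^2\le\tfrac14e^{-E-1}.$$

*Proof.* 1. Let $x_0\in B_1^j$. Near $x_0$, (3.3) shows that every term with $x_0\notin B_2^i$ is dominated by the $j$-th term. So $\mathcal K_cu$ is locally the maximum of a fixed finite family. Each member of the family has the required property, since $dd^c(c\eta_i)\ge-Cc\,\omega$.

2. Semiconcavity and $\int f(r\zeta)\,d\nu=O(r^2)$ give $M^i_rh\le h+Cr^2$. Take $r=\sqrt c$.

3. Put $c=e^{E+1}r^2$. In the infimum defining $\mathcal K_c^iu(x)$, radii $r'\le r$ give values at least $u(x)+c(E+1)$. Radii $r'>r$ give values at least $M_r^iu(x)$. Since $\mathcal K_c^iu(x)\le u(x)+cE$, we get
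$$M_r^iu(x)-u(x)\le cE=Ee^{E+1}r^2\le e^{2E}r^2.\qquad∎$$

## 4. Proof of Theorem C

Take $G=\{\pm1\}$. The function $u=P_\theta(h)$ is $\theta$-psh because $h$ is continuous. Choose a strict potential $\psi\le h$, finite on $\mathrm{Amp}(\theta)$, with $\theta+dd^c\psi\ge\delta\omega$. By Proposition 3.2,
$$\frac{\delta(\mathcal K_cu-C_hc)+C_1c\,\psi}{\delta+C_1c}$$
is $\theta$-psh and at most $h$. It is therefore at most $u$. Rearranging gives $\mathcal K_cu\le u+cE$ with $E=C(1-\psi)$.

Apply Proposition 3.2(3) to the discs $f(w)=wa$ with $|a|=1$. For small $r$, locally uniformly in $x\in B_1^i\cap\mathrm{Amp}(\theta)$,
$$u(x+ra)+u(x-ra)-2u(x)\le2e^{2E(x)}r^2.$$
Hence $D^2u\le Ce^{-C\psi}I$ in the sense of distributions. Since $u$ is quasi-psh, also $\Delta u\ge-C$. Together these give $|D^2u|\le Ce^{-C\psi}$ on $B_1^i\cap\mathrm{Amp}(\theta)$. ∎

## 5. Proof of Theorem B

In this section $G$ is the circle.

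### Step 1. A barrier

Subtract a constant from $\varphi_0$ and a multiple of $1+t$ from $\beta$, and multiply $\rho$ by a small positive constant. We may then assume
$$\beta_0\le\varphi_0\le-1,\qquad\dot\beta\le\min\{0,F(\delta\omega)-\delta\},\qquad dd^c\rho\ge-\delta\omega.$$
For $0<\varepsilon\le1$, the function $\beta+\varepsilon\rho$, extended by $-\infty$ off $\Omega$, is a $(-\delta)$-subsolution on $X\times[0,S)$. Put $b=\beta+\rho$.

Fix $N>0$ with $\theta_0\le N\omega$. By [BK, Theorem 1], $\varphi_0$ is a decreasing limit of smooth $N\omega$-psh functions $h_j$. We may assume $h_j\le0$. Let $h$ be one of them, and put $u=\Pi(h)$. Constants written $C$ will be independent of $h$.

Maximality gives $u\ge\beta+\varepsilon\rho$ for every $\varepsilon$. So on $\Omega\times[0,S)$,
$$\beta\le u\le C,\qquad u-b\ge-\rho\ge0. \tag{5.1}$$

Suppose $v$ is a $\kappa$-subsolution on $X\times[0,S')$, with $\kappa>0$ and $v_0\le h$. Then $(\delta v+\kappa b)/(\delta+\kappa)$ is a subsolution with initial values at most $h$. Hence
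$$v\le u+\frac\kappa\delta(u-b)\quad\text{on }\Omega\times[0,S'). \tag{5.2}$$

### Step 2. Bounds in space and time

Apply (5.2) to $v=\mathcal K_cu-C_hc$. Proposition 3.2 gives, for small $r$,
$$M_r^iu-u\le e^{2E}r^2,\qquad E=C_h+\frac{C_1}\delta(u-b). \tag{5.3}$$
Use the discs $f(w)=wa$ and let $r\to0$. We obtain $dd^cu_t\le e^{2E_0}I$, as currents, on every open subset of $B_1^i\cap\Omega$ where $E\le E_0$. Thus $dd^cu_t$ is locally bounded on $\Omega$, uniformly in $t\in(0,S)$.

For $\lambda\in[\frac12,2]$ and $t<\min(S,S/\lambda)$, consider
$$v(x,t)=\lambda^{-1}u(x,\lambda t)+|1-\lambda^{-1}|\,h(x).$$
Since $h\le0$, we have $v_0\le h$. We also have
$$\lambda^{-1}\theta_{\lambda t}\le\theta_t+C|\lambda-1|\omega,\qquad dd^ch\ge-N\omega,\qquad F(\lambda\alpha)=F(\alpha)+n\log\lambda.$$
So $v$ is a $C|\lambda-1|$-subsolution. Using (5.2), $b\le h\le0$ and $b\le u\le C$, we get
$$u(x,\lambda t)-u(x,t)\le C|\lambda-1|\,(1-b(x,t)). \tag{5.4}$$
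This holds for $\lambda$ on both sides of $1$. Hence $u$ is locally Lipschitz in time on $\Omega\times(0,S)$, uniformly in $h$.

### Step 3. Smoothness

We use the parabolic Evans–Krylov theorem for viscosity solutions [W]. It applies to operators $\mathcal G(M,x,t)$ that are uniformly elliptic and concave in $M$, and Lipschitz in $(x,t)$ uniformly in $M$. It states that continuous viscosity solutions of $\dot u=\mathcal G(D^2u,x,t)$ are locally $C^{2+\alpha,1+\alpha/2}$ for some $\alpha>0$, with interior estimates.

**Lemma 5.1.** *Let $W\Subset\Omega\times(0,S)$ be a coordinate cylinder and $\Lambda\ge1$. Suppose that on $W$ the function $u=\Pi(h)$ is $\Lambda$-Lipschitz in $t$, $|u|\le\Lambda$, and $\theta_t+dd^cu_t\le\Lambda I$. Then $u$ is a smooth solution of (1.1) on $W$ with $\theta_t+dd^cu_t>0$. Its derivatives satisfy interior bounds depending only on $\Lambda,W,\theta,\mu$.*

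*Proof.* The slices $u_t$ are quasi-psh, uniformly bounded, and have uniformly bounded Laplacians. They are therefore locally uniformly Lipschitz, and $u$ is continuous.

For $m\ge\Lambda$, let $\phi_m:\mathbb R\to\mathbb R$ equal $\log$ on $[1/m,m]$, extended by its tangent lines at the two endpoints. Put
$$F_m(A)=\sum_j\phi_m(\lambda_j(A))-\gamma.$$
Then $F_m\ge F$. The operator $F_m(\theta_t+dd^cu)$ is concave and uniformly elliptic in the real Hessian of $u$. Choose $m$ so large that $-\log m+(n-1)\log\Lambda-\gamma<-\Lambda$. Then
$$A\le\Lambda I\ \text{ and }\ F_m(A)\ge-\Lambda\quad\Longrightarrow\quad A\ge I/m\ \text{ and }\ F_m(A)=F(A). \tag{5.5}$$

We claim that $u$ is a viscosity solution of $\dot u=F_m(\theta_t+dd^cu)$. It is a subsolution because $F\le F_m$.

Suppose that $q$ touches $u$ from below at $p$, and that $\dot q<F_m(A)$ there, where $A=\theta_t+dd^cq$. The hypotheses give $A\le\Lambda I$ and $\dot q\ge-\Lambda$ at $p$. By (5.5), $A>0$ and $\dot q<F(A)$ at $p$. For small $r$ and $\varepsilon$, the function
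$$q'=q+\varepsilon\big(r^2/2-|(x,t)-p|^2\big)$$
is then a subsolution on the ball of radius $r$ about $p$. It lies below $u$ near the boundary of the ball and above $u$ at $p$. Replacing $u$ by $\max(u,q')$ in the ball contradicts maximality. This proves the claim.

By [W], $u$ is locally $C^{2+\alpha,1+\alpha/2}$. By (5.5), it solves (1.1) with $I/m\le\theta_t+dd^cu\le\Lambda I$. Schauder theory gives the higher estimates. ∎

By Step 2 and Lemma 5.1, $u$ is a smooth solution on $\Omega\times(0,S)$.

### Step 4. An estimate independent of $h$

Put $\tilde\omega=\theta_t+dd^cu$, and write
$$\tau=\mathrm{tr}_\omega\tilde\omega,\qquad\tau^*=\mathrm{tr}_{\tilde\omega}\omega,\qquad\tilde\Delta=\mathrm{tr}_{\tilde\omega}dd^c.$$
Note that $\tau\tau^*\ge1$. We need the following form of the Aubin–Yau inequality:
$$(\partial_t-\tilde\Delta)\log(1+\tau)\le C\tau^*. \tag{5.6}$$

Since our forms need not be closed, we include the proof. Let $g$ and $\tilde g$ be the matrices of $\omega$ and $\tilde\omega$. After a linear change of coordinates, $g=I$ and $\tilde g=\mathrm{diag}(\lambda_i)$ at the given point. We have
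$$\partial_i\tilde g_{k\bar l}=\partial_k\tilde g_{i\bar l}+O(1),\qquad\partial_i\partial_{\bar i}\tilde g_{k\bar k}=\partial_k\partial_{\bar k}\tilde g_{i\bar i}+O(1).$$
Differentiating $\dot u=\log\det\tilde g-\gamma$ twice therefore gives
$$(\tilde\Delta-\partial_t)\tau\ge\sum_{i,k,l}\frac{|\partial_k\tilde g_{i\bar l}|^2}{\lambda_i\lambda_l}+2\,\mathrm{Re}\sum_{i,k,l}\frac{\partial_{\bar i}g^{k\bar l}\,\partial_k\tilde g_{i\bar l}}{\lambda_i}-C(1+\tau)\tau^*.$$
Set $Y_{ikl}=\partial_k\tilde g_{i\bar l}+\lambda_l\overline{\partial_{\bar i}g^{k\bar l}}$. Completing the square,
$$(\tilde\Delta-\partial_t)\tau\ge\sum_{i,k,l}\frac{|Y_{ikl}|^2}{\lambda_i\lambda_l}-C(1+\tau)\tau^*.$$
Since $\partial_i\tau=\sum_kY_{ikk}+O(1)$, the Cauchy–Schwarz inequality gives
$$|\partial_i\tau|^2\le(1+\tau)\Big(\sum_k\frac{|Y_{ikk}|^2}{\lambda_k}+C\Big).$$
The last two inequalities imply (5.6).

Now consider
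$$Q=t\log(1+\tau)-A(u-b),$$
where $A\ge2$ is large and independent of $h$. By (5.3),
$$\log(1+\tau)\le C'_h+\frac{2C_1}{\delta}(u-b).$$
The coefficient of $u-b$ here does not depend on $h$. If $A\ge2C_1S/\delta+1$, then (5.1) gives $Q\le C_h't+\rho$. So if $Q$ is positive somewhere on $\Omega\times(0,S']$, where $S'<S$, it attains its maximum on that set.

We have $(\partial_t-\tilde\Delta)(u-b)\ge\dot u-n+\delta\tau^*$. For $A$ large, (5.6) shows that at the maximum point
$$\tau^*+A\dot u\le\log(1+\tau)+An.$$
The equation gives the elementary bounds
$$1+\tau\le\tau(1+\tau^*)\le Ce^{\dot u}(1+\tau^*)^n,\qquad\dot u\ge-n\log\tau^*-C.$$
The first yields $\tau^*+(A-1)\dot u\le n\log(1+\tau^*)+C$ at the maximum point. The second then gives $\tau^*\le C$ there. It follows in turn that $\dot u\le C$ and $\tau\le C$ there. Since $u\ge b$, we conclude that $Q\le C$ everywhere. Thus
$$t\log(1+\tau)\le C(1-b)\quad\text{on }\Omega\times(0,S). \tag{5.7}$$

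### Step 5. The limit and the initial values

By (5.1), (5.4), (5.7) and Lemma 5.1, the functions $\Pi(h_j)$ are bounded in $C^\infty_{\rm loc}(\Omega\times(0,S))$. They decrease to $\varphi=\Pi(\varphi_0)$. Hence $\varphi$ is a smooth solution with the stated bounds.

For a large constant $a$ and small $t$, put
$$w_t=(1-at)\varphi_0+at\,b_0+n(t\log t-t)-Ct,\qquad w_0=\varphi_0.$$
Then $\theta_t+dd^cw_t\ge(a\delta-C)t\omega\ge t\omega$. Since $b_0\le\varphi_0$, also $\dot w\le n\log t-C\le F(t\omega)$ on $\Omega$. So $w$ is a subsolution, and $\varphi\ge w$.

Together with upper semicontinuity, this gives $\varphi_t\to\varphi_0$ pointwise on $\Omega$. For small $t$ we have $b_0-C\le\varphi_t\le C$, and $b_0$ is quasi-psh. Dominated convergence gives the $L^1$ limit. Theorem B is proved. ∎

### Uniqueness

A continuous subsolution is a *viscosity solution* if also $\dot q\ge F(\theta_t+dd^cq)$ at every point with $t>0$ where a smooth $q$ touches it from below.

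**Lemma 5.2.** *In the setting of Theorem B, let $u$ be a continuous viscosity solution on $\Omega\times[0,S)$ with $u_0=\varphi_0$ and $V_{\theta_t}-C\le u_t\le C$. Then $u=\varphi$.*

*Proof.* The function $(1-\varepsilon)u+\varepsilon b$, extended by $-\infty$, is a subsolution on $X\times[0,S)$ with initial values at most $\varphi_0$. Letting $\varepsilon\to0$ gives $u\le\varphi$.

Conversely, put $w=(1-\varepsilon)\varphi+\varepsilon b-\varepsilon/(S-t)$. Since $\varphi_t\le V_{\theta_t}+C$ and $b-\varphi\le\rho$,
$$w-u\le C+\varepsilon\rho-\varepsilon/(S-t).$$
Also $w-u$ is usc and negative at $t=0$. A positive supremum would therefore be attained in $\Omega\times(0,S)$. There $w$ is smooth and $\dot w<F(\theta_t+dd^cw)$, which contradicts the assumption on $u$. So $w\le u$, and we let $\varepsilon\to0$. ∎

In particular, after undoing the normalization, the viscosity flow of [Tô] starting from a Kähler metric is our flow.

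**Remark 5.3.** Let $X$ be Kähler, $\theta$ closed and big, and $\lambda\ge0$. Suppose $v$ is $\theta$-psh, $v-V_\theta$ is bounded, and $(\theta+dd^cv)^n=e^{\lambda v}\mu$ in the non-pluripolar sense. On $\mathrm{Amp}(\theta)$, $v$ is continuous [D+, Theorem D], and hence a viscosity solution [EGZ]. Then
$$(1+\lambda t)v+n\int_0^t\log(1+\lambda s)\,ds$$
is a viscosity solution of (1.1) for $\theta_t=(1+\lambda t)\theta$. Apply Lemma 5.2 with $\beta=(1+\lambda t)\psi$, where $\psi$ is a strict potential finite on $\mathrm{Amp}(\theta)$. It shows that $v$ is smooth on $\mathrm{Amp}(\theta)$.

## 6. Proof of Theorem A

**Existence.** Take $\mu=\omega^n$. Let $0<S<T$, and let $\psi$ be a strict potential for $\theta_S$ that is finite on $\mathrm{Amp}(\theta_S)$. For $\beta_t=t\psi/S$ we have
$$\theta_t+dd^c\beta_t=(1-t/S)\,\omega+(t/S)(\theta_S+dd^c\psi).$$
This is bounded below by a positive multiple of $\omega$, uniformly for $0\le t\le S$. The same identity shows that the big times form an interval, and that $\mathrm{Amp}(\theta_t)$ decreases with $t$. A strict potential for $\theta_t$ remains one at nearby times. Therefore
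$$\mathcal U=\bigcup_{0<S<T}\mathrm{Amp}(\theta_S)\times[0,S),$$
and $\mathcal U$ is open.

By §2, $\varphi=\Pi(0)$ is defined consistently on $X\times[0,T)$. Theorem B, with $\rho=\psi$ and the above $\beta$, shows that $\varphi$ is a smooth solution on $\mathcal U\cap\{t>0\}$. The classical short-time solution is a subsolution, and it dominates all competitors by the comparison in §2. So it equals $\varphi$, and $\varphi$ is smooth up to $t=0$.

**Singularity type and uniqueness.** For $t\le S$, the function $\varphi_t$ is $\theta_t$-psh and uniformly bounded above. Thus $\varphi_t\le V_{\theta_t}+C_S$.

For the lower bound, consider on $X\times[0,S)$ the function
$$w_t=\frac tS\,V_{\theta_S}+n\int_0^t\log(1-s/S)\,ds,\qquad w_0=0.$$
It satisfies $\theta_t+dd^cw_t\ge(1-t/S)\omega$, and $\dot w\le n\log(1-t/S)$ wherever it is finite. It is therefore a subsolution, and $w\le\varphi$. Letting $t\uparrow S$ and using upper semicontinuity,
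$$\varphi_S\ge V_{\theta_S}-nS\qquad\text{for every }S<T.$$
Uniqueness follows from Lemma 5.2, applied on each $\mathrm{Amp}(\theta_S)\times[0,S)$.

**Assertion 1.** For $s>0$, put
$$\varphi^s(x,t)=s\,\varphi(x,t/s)+nt\log s.$$
By scaling, this is the largest subsolution with zero initial data for the family $s\omega+t\chi$. Maximality and stability under convex combinations show that $\varphi^s$ is nondecreasing and concave in $s$. At $s=1$ we get
$$0\ge\partial_s^2\varphi^s=t^2\ddot\varphi-nt.$$

**Assertion 2.** Let $\psi$ be a strict potential for $\chi$, finite on $\Omega=\mathrm{Amp}(\chi)$, with $\chi+dd^c\psi\ge\delta\omega$. Then $T=\infty$ and $\Omega\subset\mathrm{Amp}(\theta_t)$ for all $t$. The function
$$\underline w=t(\psi+n\log\delta)+n(t\log t-t),\qquad \underline w_0=0,$$
is a subsolution for the family $t\chi$. Hence $\underline w\le\varphi^s\le\varphi^1$ for $0<s\le1$.

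Apply Theorem B on the time interval $[\frac12,2]$, with forms $s\omega+t\chi$, initial data $\varphi^s_{1/2}$ and $\beta=t\psi$. Its hypotheses hold uniformly in $s\le1$. By Lemma 5.2, the solution it provides is $\varphi^s$. So as $s\downarrow0$, the functions $\varphi^s$ decrease to a solution $\varphi^0$ for the family $t\chi$, and they converge in $C^\infty_{\rm loc}(\Omega\times(\frac12,2))$.

The identity $\varphi^s_t=t\varphi_1^{s/t}+nt\log t$ gives
$$\varphi^0_t=tv+n(t\log t-t),\qquad v:=\varphi_1^0+n.$$
At $t=1$ the equation reads $(\chi+dd^cv)^n=e^v\omega^n$, with $\chi+dd^cv>0$. Moreover,
$$s\,\omega_{1/s}=s\omega+\chi+dd^c\varphi_1^s\longrightarrow\chi+dd^cv\quad\text{in }C^\infty_{\rm loc}(\Omega).$$

Finally, let $v'$ be another smooth solution on $\Omega$ that is bounded above and has $\chi+dd^cv'>0$. The function
$$(1-\varepsilon)\big(tv'+n(t\log t-t)\big)+\varepsilon\underline w,$$
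extended by $-\infty$ off $\Omega$ for $t>0$, is a subsolution for $t\chi$ with zero initial data. It lies below every $\varphi^s$. Letting $s,\varepsilon\to0$ gives $v'\le v$. ∎

**Remark 6.1.** Suppose $X$ is Kähler of general type and $\chi=-\mathrm{Ric}\,\omega$. The singular Kähler–Einstein potential $v'$ of [BEGZ, Theorem 6.1] has minimal singularities, and it is smooth on $\Omega$ by Remark 5.3. Thus $v\ge v'$ also has minimal singularities, and $v=v'$ by the uniqueness in that theorem. The normalized flow therefore converges to the Kähler–Einstein metric in $C^\infty_{\rm loc}(\mathrm{Amp}(K_X))$, for every initial metric. This strengthens the convergence of potentials proved in [Tô, Da].
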